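# II₁ factors with finite positive 1-bounded entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hayes, Jekel and Kunnawalkam Elayavalli asked whether a tracial von Neumann algebra can have 1-bounded entropy strictly between 0 and ∞. We show that every positive real number is the 1-bounded entropy of a finitely generated II₁ factor. The factors come from large-$n$ limits of discretized matrix control problems with norm-truncated controls.

## 1. Introduction

The 1-bounded entropy $h(M)$ is an invariant of tracial von Neumann algebras, implicit in work of Jung [J1] and defined by Hayes [H]. It counts matrix approximations of $M$, up to unitary conjugation, on the scale $e^{n^2}$. Finiteness of $h(M)$ is called *strong 1-boundedness*. The following was known.

* $h(M)\le0$ if $M$ is hyperfinite, has diffuse centre, has property Γ or a Cartan subalgebra, or is a tensor product of diffuse algebras [H].
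* $h(M)=\infty$ for free products of diffuse Connes-embeddable algebras [J1].
* $h(M)<\infty$ for property (T) factors [HJK1], for finitely presented sofic groups with vanishing first $\ell^2$-Betti number [S1], and for finitely presented icc inner amenable groups [HK]. These results give no positive lower bound.

Whether $0<h(M)<\infty$ can occur at all is left open in [HJK1, §1.1]. To my knowledge, every value computed so far is $-\infty$, $0$ or $\infty$. The question has added interest because the recently announced isomorphism of the free group factors shows that free entropy dimension is not an invariant [O, S2].

**Theorem.** *For every $\lambda\in(0,\infty)$ there is a finitely generated II₁ factor $M$ with $h(M)=\lambda$.*

Thus strong 1-boundedness does not imply $h\le0$. These factors are prime and full and have no Cartan subalgebra. The invariant $h$ distinguishes all their amplifications, so their fundamental groups are trivial [HJK1, Cor. 1.4]. We do not decide whether a property (T) factor can have $h>0$.

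**Method.** Our construction has parallels with the scheme by which Gangbo, Jekel, Nam and Palmer [GJNP, §§4–5] pass from matrix control problems to von Neumann algebras. They discretize with errors uniform in the dimension, truncate controls in operator norm at a price bounded by their $L^2$ energy, and select a limit by compactness of noncommutative laws. We use similar steps to construct an algebra, without invoking their convergence theorem.

We first find a polynomial equation $R(z,c)=0$ with $e^{m^2}$ nondegenerate solutions $z$ for one tuple $c$ of $m\times m$ matrices. Using these solutions as a discrete set of controls, we steer near any target matrix. The data still needed, namely $c$, some unitaries and some low-rank corrections, have at most half as many entries as the target. We encode those data by the same procedure, recursively. Infinitely many halvings remove all continuous parameters and leave a finite, positive amount of entropy.

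## 2. Conventions and tools

On $M_m=M_m(\mathbb C)$, $\operatorname{tr}$ is the normalized trace, $\|\cdot\|_p$ are the associated norms, $\|\cdot\|$ is the operator norm, and $\langle x,y\rangle=\operatorname{Re}\operatorname{tr}(x^*y)$. On tuples, $\|\cdot\|$ is the maximum and $\|\cdot\|_2$ the Euclidean sum. Constants never depend on the matrix size. We write $P_\varepsilon(\Omega)$ for the least number of sets of diameter at most $\varepsilon$ that partition $\Omega$.

Let $(x_i)_{i\in I}$ be a countable generating family of $(M,\tau)$ with $\|x_i\|\le2$. For a weak-$*$ neighbourhood $O$ of its $*$-law, let $\Gamma_n(O)$ be the set of families of $n\times n$ matrices of norm at most 3 with law in $O$. For finite $F\subset I$ put
$$d_F(X,Y)=\min_{U\in U(n)}\|(UX_iU^*-Y_i)_{i\in F}\|_2 .$$
Then
$$h(M)=\sup_{F,\varepsilon}\ \inf_O\ \limsup_{n\to\infty}\ n^{-2}\log P_\varepsilon(\Gamma_n(O),d_F).$$
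This is independent of the generators and of the norm cutoff [H, Appendix A; HJK3, Appendix]. We use two further properties.

* For diffuse summands with weights $\lambda_j$, one has $h(\bigoplus M_j)\le\sum\lambda_j^2h(M_j)$ [H, Prop. A.13].
* For a II₁ factor, $h(M^s)=s^{-2}h(M)$ [HJK1, Prop. 1.3].

We also use the following standard facts.

**(F1) Truncation.** Splitting the singular values of $x\in M_m$ at a level $\rho>0$ gives $x=x'+x''$ with
$$\|x'\|\le\rho,\qquad \operatorname{rank}x''\le\rho^{-2}\|x\|_2^2\,m.$$
Neither part has larger operator norm or 2-norm than $x$.

**(F2) Nets.** A ball of radius $r$ in real dimension $D$ has $P_\varepsilon\le(1+4r/\varepsilon)^D$. The set of matrices of rank at most $q$ and 2-norm at most $r$ has $P_\varepsilon\le(2+r/\varepsilon)^{Cqm}$ in the 2-norm [CP, Lemma 3.1]. For $\varepsilon\le1$, $U(m)$ has an operator-norm $\varepsilon$-net of size at most $(C/\varepsilon)^{m^2}$.

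**(F3) Volumes.** Volumes and standard Gaussians refer to the Euclidean norm $m\|\cdot\|_2$. A standard Gaussian $G\in M_m$ has $\mathbb E\|G\|\le4$. A 2-norm ball of radius $r$ in real dimension $\alpha m^2$ has volume at most $(2\pi er^2/\alpha)^{\alpha m^2/2}$. Also
$$\operatorname{vol}U(m)=m^{m^2/2}(2\pi)^{m(m+1)/2}\Big/\prod_{j<m}j!\ \ge1 .$$

**(F4) Concentration** [MM]. If $f$ is a 1-Lipschitz function, for $\|\cdot\|_2$, of a tuple of independent Haar unitaries, then $\mathbb P(f\le\mathbb Ef-\eta)\le e^{-m^2\eta^2/C}$ with $C$ absolute.

**(F5) Strong convergence.** Let $f$ be a fixed element of the group algebra of a free group, supported on reduced words of length $p$. Evaluate $f$ on $\operatorname{Ad}U_1,\operatorname{Ad}U_2,\dots$, where the $U_i$ are independent Haar unitaries and the action is on traceless matrices. By Bordenave–Collins [BC], the norm converges in probability to the norm of $f$ in the regular representation. By Haagerup [Ha], the latter is at most $(p+1)\|f\|_{\ell^2}$.

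## 3. Counting approximate solutions

Let $R(z,c)$ be a noncommutative $*$-polynomial in one variable $z$ and a finite tuple $c$. Let $J(z,c)$ be its derivative in $z$, a real-linear operator on $(M_m,\|\cdot\|_2)$.

Suppose $\|z\|,\|z'\|,\|c\|\le6$. Write $\Delta=z'-z$, and let $\Delta^\sharp$ stand for $\Delta$ or $\Delta^*$. Then $J(z,c)\Delta$ is a sum of boundedly many terms $a\Delta^\sharp b$. The remainder
$$Q=R(z',c)-R(z,c)-J(z,c)\Delta$$
is a sum of boundedly many terms $a\Delta^\sharp b\Delta^\sharp b'$. All these coefficients are bounded in operator norm.

The next lemma is a version of Jung's iterative covering argument [J2, HJK2].

**Lemma 1.** *Given $R$ and $K\ge1$, there is $C_1$ with the following property. Let $t>0$ and $\gamma\ge0$. Let $\Omega$ be a set of pairs $(z,c)$ of norm at most 6, such that each $J(z,c)$ has at most $\gamma m^2$ singular values below $1/K$. Suppose that*
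$$\|z'-z\|_2\le t,\qquad\|R(z',c)-R(z,c)\|_2\le t/C_1$$
*for all $(z,c),(z',c')\in\Omega$. Then $\Omega$ can be partitioned into at most $\exp(C_1(t^2+\gamma)m^2)$ sets, on each of which $z$ varies by at most $t/2$ in 2-norm.*

*Proof.* Fix $(z,c)\in\Omega$ and put $J=J(z,c)$. For each $(z',c')\in\Omega$ form $\Delta$ and $Q$ as above. Apply (F1) at level $\rho$ to the first $\Delta^\sharp$ in each term of $Q$. This gives $Q=Q'+Q''$ with
$$\|Q'\|_2\le C_0\rho t,\qquad\|Q''\|_2\le C_0t,\qquad\operatorname{rank}Q''\le C_0\rho^{-2}t^2m,$$
where $C_0$ depends only on $R$. Take $\rho=1/(16KC_0)$.

Let $\Pi$ be the spectral projection of $|J|$ for $[0,1/K)$. Partition $\Omega$ so that on each cell $\Pi\Delta$ varies by at most $t/8$ and $Q''$ by at most $t/(8K)$. By (F2), $\exp(C(\gamma+t^2)m^2)$ cells suffice.

For every $v$ we have $\|v\|_2\le\|\Pi v\|_2+K\|Jv\|_2$. So on a cell, $\Delta$ varies by at most
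$$\frac t8+K\Big(\frac{2t}{C_1}+2C_0\rho t+\frac t{8K}\Big).$$
This is at most $t/2$ if we take $C_1\ge\max(C,16K)$. ∎

## 4. An equation with many nondegenerate solutions

**Proposition 2.** *There are a $*$-polynomial $R(z,c)$ and constants $K,m_0\ge1$ with the following property. For each $m\ge m_0$ there are a tuple $c$ of contractions in $M_m$ and a finite set $T\subset U(m)$ such that $|T|\ge e^{m^2}$ and*
$$R(u,c)=0,\qquad\|J(u,c)^{-1}\|\le K/2\qquad(u\in T).$$

*Proof.* We immerse $U(m)$ in a bounded set with very large volume and moderate curvature. Some distance function then has many nondegenerate local minima.

*Step 1: the immersion.* Let $\ell$ be a large power of 2. For unitaries $a=(a_{ji})_{j\le16,\,i\le\ell}$ define
$$w_j(u)=a_{j1}u\,a_{j2}u\cdots a_{j\ell}u,\qquad g_{ji}=a_{j1}u\cdots a_{j,i-1}u\,a_{ji}.$$
Put $w=(w_1,\dots,w_{16})$. For an interval $I\subset\{1,\dots,\ell\}$ let $S_{j,I}=\sum_{i\in I}\operatorname{Ad}g_{ji}$, and write $S_j$ when $I$ is the whole interval. Call $u$ *good* if, for all traceless $H$ and all $j,I$,
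$$\|S_{j,I}H\|_2\le3|I|^{1/2}\|H\|_2,\qquad\sum_j\|S_jH\|_2^2\ge\ell\|H\|_2^2.\tag{1}$$

For fixed $u$ and independent Haar $a_{ji}$, the $g_{ji}$ are independent Haar unitaries. We have
$$\sum_jS_j^*S_j=16\ell+\sum_j\sum_{i\ne i'}\operatorname{Ad}(g_{ji}^{-1}g_{ji'}).$$
By (F5), on traceless matrices the last sum has limiting norm at most $3\sqrt{16\ell^2}=12\ell$, and $S_{j,I}$ has limiting norm at most $2|I|^{1/2}$. So (1) holds with probability tending to one. By Fubini, for $m\ge m_0(\ell)$ we can fix $a$ so that the good $u$ have Haar measure at least $1/2$.

*Step 2: curvature.* Let $u$ be good and $H$ Hermitian. Put
$$H_{ji}=g_{ji}Hg_{ji}^*,\qquad[H]^2=\|H-\operatorname{tr}H\|_2^2+\ell(\operatorname{tr}H)^2\ge\|H\|_2^2.$$
Then $w_j(e^{\mathrm itH}u)=e^{\mathrm itH_{j1}}\cdots e^{\mathrm itH_{j\ell}}w_j(u)$. Its derivatives at $t=0$ are
$$\dot w_j=\mathrm i(S_jH)w_j,\qquad\ddot w_j=-\Big(\sum_iH_{ji}^2+2\sum_{i<i'}H_{ji}H_{ji'}\Big)w_j.$$
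Separating the scalar part of $H$, we get from (1) that
$$\|\dot w\|_2^2\ge\ell[H]^2,\qquad \|S_{j,I}H\|_2\le3|I|^{1/2}[H].$$
The sum over $i<i'$ equals $\sum_I(S_{j,I^-}H)(S_{j,I^+}H)$, where $I$ runs over dyadic intervals of length at least 2 and $I^\pm$ are their halves. Hence
$$\|\ddot w_j\|_1\le(\ell+9\ell\log_2\ell)[H]^2\le10\ell\log_2\ell\,[H]^2.$$
With $\sigma=1/(320\log_2\ell)$, it follows that
$$|\langle N,\ddot w\rangle|\le\tfrac12\|\dot w\|_2^2\qquad\text{for all }N\in M_m^{16}\text{ with }\|N\|\le\sigma.\tag{2}$$

*Step 3: counting.* The normal space to $w$ at a good $u$ has real dimension $31m^2$. Project a standard Gaussian of $M_m^{16}$ onto it. By Jensen's inequality the projection has expected operator norm at most 64, so its norm is at most 128 with probability at least $1/2$. Its density is at most 1. Therefore the normal vectors with $\|N\|\le\sigma$ have volume at least $\frac12(\sigma/128)^{31m^2}$.

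Consider the map $(u,N)\mapsto w(u)+N$ on pairs with $u$ good, $N$ normal at $u$, and $\|N\|\le\sigma$. As in Weyl's tube formula, its Jacobian relative to the metric induced by $w$ is $|\det(1-A_N)|$, where $A_N$ is the shape operator. By (2) this is at least $2^{-m^2}$. At good points the induced volume element is at least $\ell^{m^2/2}$ times that of $U(m)$.

The image lies in a 2-norm ball of radius 8, which has volume at most $(4\pi e)^{16m^2}$. By the area formula, some $b\in M_m^{16}$ with $\|b\|\le2$ has at least
$$\frac14\Big[\frac{\sqrt\ell}2\Big(\frac\sigma{128}\Big)^{31}(4\pi e)^{-16}\Big]^{m^2}$$
preimages. Fix $\ell$ so large that the bracket is at least $4e$. Distinct preimages have distinct $u$, since $N=b-w(u)$. Let $T$ consist of $\lceil e^{m^2}\rceil$ of these $u$.

*Step 4: the equation.* The function $\Phi(u)=\frac12\|w(u)-b\|_2^2$ on $U(m)$ satisfies
$$\frac d{dt}\Big|_{t=0}\Phi(e^{\mathrm itH}u)=\langle H,P(u)\rangle,\qquad P=\operatorname{Im}\sum_{j,i}g_{ji}^*w_jb_j^*g_{ji}.$$
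Here $P$ is a self-adjoint $*$-polynomial in $u,a,b$. Each $u\in T$ is a critical point of $\Phi$, so $P(u)=0$. By (2), the second derivative there is
$$\langle H,dP(\mathrm iHu)\rangle=\|\dot w\|_2^2-\langle N,\ddot w\rangle\ge\|H\|_2^2.$$
Thus $\|dP(\mathrm iHu)\|_2\ge\|H\|_2$.

Set $c=(a,b/2)$ and $R(z,c)=zz^*-1+\mathrm iP(z)$. For $u\in T$ and Hermitian $X,H$,
$$J(u,c)\big((X+\mathrm iH)u\big)=2X+\mathrm i\big(dP(\mathrm iHu)+dP(Xu)\big).$$
The real part controls $X$. Since $\|dP(Xu)\|_2\le C\|X\|_2$, the imaginary part then controls $H$. This bounds $J(u,c)^{-1}$ independently of $m$. ∎

From now on $R$, $K$ and $m_0$ are fixed, as are $c$ and $T$ in each size $m\ge m_0$. Let $d$ be the length of the tuple $c$.

## 5. Two control problems

In the first problem the controls come from the finite set $T-T$ and the terminal cost is the distance to a target. We solve the convex relaxation by duality, using random rotations as in [BLM], and round by Maurey's sampling argument.

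**Lemma 3.** *There are constants $A,C$ such that, for all $L\ge2$ and $m\ge m_0$, there are unitaries $p_l,q_l\in U(m)$, $1\le l\le L$, with the following property. For every contraction $g\in M_m$ there are $u_l^\pm\in T$ with*
$$\Big\|g-\frac AL\sum_{l=1}^Lp_l(u_l^+-u_l^-)q_l\Big\|_2\le C\sqrt{\frac{\log L}L}.$$

*Proof.* Apply Lemma 1 repeatedly with $\gamma=0$. It shows that a subset of $T$ of diameter at most $t$ has at most $\exp(2C_1t^2m^2)$ points. So for a small constant $t_0>0$, a maximal $t_0$-separated subset of $T$ has at least $e^{m^2/2}$ points.

Define seminorms
$$\varphi(y)=\max_{v\in T-T}\langle y,v\rangle\le2\|y\|_1,\qquad\bar\varphi(y)=\mathbb E\,\varphi(p^*yq^*),$$
where $p,q$ are independent Haar unitaries. For a standard Gaussian $G$, the variable $\langle G,v\rangle$ has standard deviation $\|v\|_2/m$. Sudakov's minoration and unitary invariance therefore give $\mathbb E\bar\varphi(G)=\mathbb E\varphi(G)\ge t_0/C$.

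Every contraction is an average of two unitaries, so $\bar\varphi(G)\le\|G\|\bar\varphi(1)$. Hence $\bar\varphi(1)\ge1/A$ for a constant $A$. Averaging the unitary conjugates of $|y|$ gives
$$A\bar\varphi(y)=A\bar\varphi(|y|)\ge A\bar\varphi(1)\operatorname{tr}|y|\ge\|y\|_1.$$

Take the $p_l,q_l$ independent and Haar distributed. The convex set $\mathcal K=\frac AL\sum_lp_l\operatorname{conv}(T-T)q_l$ has support function
$$\psi(y)=\frac AL\sum_l\varphi(p_l^*yq_l^*).$$
For $\|y\|_2=1$, this has mean at least $\|y\|_1$. By Hölder's inequality it is $C/\sqrt L$-Lipschitz in the unitaries.

Apply (F4) and a union bound over an $L^{-1/2}$-net of the unit sphere, of size at most $(3\sqrt L)^{2m^2}$. Since $\psi$ is $2A$-Lipschitz in $y$, some choice of the unitaries satisfies
$$\psi(y)\ge\|y\|_1-C\sqrt{\log L/L}\qquad\text{whenever }\|y\|_2=1.$$
For a contraction $g$ we have $\langle y,g\rangle\le\|y\|_1$. By separation, $g$ is within $C\sqrt{\log L/L}$ of some point $\frac AL\sum p_lv_lq_l$ of $\mathcal K$.

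Replace each $v_l$, independently, by a random element of $T-T$ with mean $v_l$. The mean square change in the sum is at most $4A^2/L$, so some outcome proves the lemma. ∎

In the second problem we steer a solution to a solution of a perturbed equation. The inverse Jacobian is bounded only in 2-norm, so Newton's method might leave the operator-norm neighbourhood where the Jacobian is controlled. We therefore truncate the controls (compare [GJNP, §4]). The discarded parts have small rank.

**Lemma 4.** *There are $\varepsilon_0>0$, $C$ and a power $D$ of 2 with the following property. Let $u\in T$ and $\|\tilde c-c\|\le\varepsilon\le\varepsilon_0$. For $i\ge0$ let $\mathcal S_i\subset M_m$ be a set such that every contraction of rank at most $D\varepsilon^24^{-i}m$ is within $\varepsilon4^{-i}$, in operator norm, of an element of $\mathcal S_i$. Then there are $z\in M_m$ and $r_i\in\mathcal S_i$ with*
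$$\|z\|\le2,\qquad\|z-u\|_2\le C\varepsilon,\qquad\|J(z,\tilde c)^{-1}\|\le K,$$
$$\Big\|R(z,\tilde c)-\sum_{i<j}r_i\Big\|_2\le4^{-j}\qquad(j\ge0).\tag{3}$$

*Proof.* Put $J_0=J(u,c)$. Let $\Lambda\ge8$ be a Lipschitz constant for $R$, in both norms, on the operator-norm ball of radius 6. Choose $0<\rho\le1/(2\Lambda)$ so that
$$\|J(z,\tilde c)-J_0\|\le\frac1{8K}\qquad\text{whenever }\|z-u\|,\|\tilde c-c\|\le\rho.\tag{4}$$
Take $\varepsilon_0\le\rho$ with $(\Lambda+2)\varepsilon_0\le1/2$.

Start from $z_0=u$ and write $e_j=R(z_j,\tilde c)-\sum_{i<j}r_i$. We maintain the bound $\|e_j\|_2\le\Lambda\varepsilon4^{-j}$. It holds for $j=0$, since $\|e_0\|\le\Lambda\varepsilon$.

By (F1), write $-J_0^{-1}e_j=\xi_j+\zeta_j$ with
$$\|\xi_j\|\le\rho2^{-j-1},\qquad\|\xi_j\|_2\le K\|e_j\|_2,\qquad\operatorname{rank}\zeta_j\le C\varepsilon^24^{-j}m.$$
Set $z_{j+1}=z_j+\xi_j$. All the $z_j$ stay within $\rho$ of $u$ in operator norm. By (4), the matrix $f_j=R(z_{j+1},\tilde c)-\sum_{i<j}r_i$ satisfies
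$$\|f_j+J_0\zeta_j\|_2=\|f_j-e_j-J_0\xi_j\|_2\le\|e_j\|_2/8.$$

The operator $J_0$ increases rank by at most a constant factor. Choose $D$ so that $\operatorname{rank}J_0\zeta_j\le D\varepsilon^24^{-j}m$. Let $f_j'$ be the best approximation to $f_j$ of at most this rank, obtained by keeping the largest singular values. Then
$$\|f_j-f_j'\|_2\le\|e_j\|_2/8,\qquad\|f_j'\|,\ \|f_j-f_j'\|\le\|f_j\|.$$
Provided $\|f_j\|\le1$, we can choose $r_j\in\mathcal S_j$ within $\varepsilon4^{-j}$ of $f_j'$. Then
$$\|e_{j+1}\|_2\le(\Lambda/8+1)\varepsilon4^{-j}\le\Lambda\varepsilon4^{-j-1}.$$

The proviso holds inductively. Indeed, $\|f_j\|\le\|e_j\|+\Lambda\rho2^{-j-1}$ and $\|e_{j+1}\|\le\|f_j\|+\varepsilon4^{-j}$, so $\|f_j\|\le\Lambda\varepsilon+\Lambda\rho+2\varepsilon\le1$.

The limit $z=\lim z_j$ satisfies $\|z-z_j\|_2\le C\varepsilon4^{-j}$. So the left side of (3) is at most $C\varepsilon4^{-j}$, and (3) follows after decreasing $\varepsilon_0$. The bound on the inverse Jacobian follows from (4). ∎

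## 6. The recursive system

### Expansions

Call $Y\subset M_m$ a *digit set* if every contraction is within $1/2$, in operator norm, of an element of $Y$. By approximating and doubling the error repeatedly, every contraction is then within $2^{-t}$ of a *$t$-digit expansion*
$$\sum_{i=0}^{t-1}2^{-i}y_i,\qquad y_i\in Y.$$

Let $\delta$ be a negative power of 2, and let $0<\eta<1$. A contraction of rank at most $\delta m$ is the product of an $m\times\delta m$ contraction and a $\delta m\times m$ contraction. These factors consist of $2/\delta$ square blocks in total. Let $\operatorname{Low}(\delta,\eta)$ be the same product with each block replaced by a $t$-digit expansion, where $t=\lceil\log_2(3/(\delta\eta))\rceil$. This expression has three properties.

* **Approximation.** With digits from a digit set in $M_{\delta m}$, it approximates any contraction of rank at most $\delta m$ within $\eta$ in operator norm. Indeed, each factor is approximated within $\eta/3$.
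* **Area.** It has $2t/\delta$ digits of relative size $\delta$. The sum of their squared relative sizes is $2t\delta$.
* **Continuity.** On digits of norm at most 3, changing every digit by at most $\varepsilon$ in its own normalized 2-norm changes the value by at most $24\varepsilon/\delta$ in 2-norm.

If $\delta m<1$, we omit the digits and read the expression as 0. The approximation property still holds.

### Nodes

Let $k$ be a large power of 16, and put
$$L=k^{3/2},\qquad\delta_i=Dk^{-2}4^{-i}\quad(i\ge0).$$
A *node of size $m$* has its own variables: an output $y\in M_m$ and matrices $z_\alpha\in M_{m/k}$. The index is $\alpha=(\beta,l,\pm)$, with $\beta\in\{1,\dots,k\}^2$ and $1\le l\le L$.

The node also uses the following expressions. Every digit in them is the output of a separate *child* node of the appropriate size.

* The $d$ entries of $\tilde c$, and $\tilde p_l,\tilde q_l$ for $l\le L$, are $(\log_2k)$-digit expansions of size $m/k$.
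* For each $\alpha$ and $i\ge0$, $r_{\alpha,i}$ is an expression $\operatorname{Low}(\delta_i,4^{-i}/k)$ of size $m/k$.
* $r_*$ is an expression $\operatorname{Low}(k^{-1/4},1/(4k^2))$ of size $m$.

The relations at the node are
$$R(z_\alpha,\tilde c)=\sum_{i\ge0}r_{\alpha,i}\quad\text{with convergence in 2-norm},\tag{R1}$$
$$J(z_\alpha,\tilde c)^*J(z_\alpha,\tilde c)\ge K^{-2},\tag{R2}$$
$$y=\Big[\frac AL\sum_{l=1}^L\tilde p_l(z_{\beta,l,+}-z_{\beta,l,-})\tilde q_l\Big]_\beta+k^2r_*.\tag{R3}$$
The bracket in (R3) is a $k\times k$ block matrix.

Let $s_\iota$ be the size of child $\iota$ divided by $m$. It is a negative power of 2 that does not depend on $m$. Counting the three kinds of children gives
$$\sum_\iota s_\iota^2\le\frac{(d+2L)\log_2k}{k^2}+CL\sum_{i\ge0}\delta_i(i+\log k)+Ck^{-1/4}\log k=O(k^{-1/4}\log k).$$
So for large $k$,
$$\sum_\iota s_\iota^2\le\frac12,\qquad\sum_\iota s_\iota^2\log(1/s_\iota)<\infty.\tag{5}$$
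The second series converges because, for fixed $k$, the children with index $i$ contribute $O((i+1)^24^{-i})$.

**Lemma 5.** *For all sufficiently large $k$ the following holds. Let $m\ge km_0$ be a power of 2. Suppose each child of size at least 1 may take any output in some digit set. Then the outputs $y$ obtainable subject to (R2), (R3), the bounds $\|y\|,\|z_\alpha\|\le2$, and (R1) with the rate (3), form a digit set.*

*Proof.* Let $g\in M_m$ be a contraction, with blocks $g_\beta\in M_{m/k}$. Apply Lemma 3 in size $m/k$ to each block, obtaining elements $u_\alpha\in T$. The same $c,p_l,q_l$ serve all blocks. Choose $\tilde c,\tilde p_l,\tilde q_l$ within $1/k$ of them.

Apply Lemma 4 to each $u_\alpha$ with $\varepsilon=1/k$, taking for $\mathcal S_i$ the possible values of $r_{\alpha,i}$. This gives $z_\alpha$ satisfying (3) and (R2), with $\|z_\alpha\|\le2$ and $\|z_\alpha-u_\alpha\|_2\le C/k$.

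Let $y_0$ be the block matrix in (R3). Each block of $g-y_0$ has operator norm at most $C$ and 2-norm at most $Ck^{-3/4}\sqrt{\log k}$, with $C$ independent of $k$. Hence
$$\|g-y_0\|\le Ck,\qquad\|g-y_0\|_2^2=\frac1k\sum_\beta\|(g-y_0)_\beta\|_2^2\le Ck^{-1/2}\log k.$$
Split $g-y_0$ at level $1/4$ by (F1). For large $k$, the low-rank part has norm at most $k^2$ and rank at most $k^{-1/4}m$. So it is within $1/4$ of a value of $k^2r_*$. The resulting $y$ satisfies $\|g-y\|\le1/2$, and in particular $\|y\|\le2$. ∎

Fix $k$ satisfying (5) and Lemma 5. Constants may now depend on $k$.

Giving every child its own children produces a countable rooted tree. Let $s_v$ be the size of node $v$ relative to the root. By (5),
$$\sum_vs_v^2\le2.\tag{6}$$

### Solutions in von Neumann algebras

Let $\mathcal D=\bigcup_NM_{2^N}$, with the usual unital inclusions. When $2^N$ divides $n$, the *standard* copy of $M_{2^N}$ in $M_n$ consists of the $2^N\times2^N$ block matrices with scalar blocks.

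Suppose $\mathcal D\subset M$ unitally. We interpret a variable of relative size $s$ as an element of the corner $e_sMe_s$, where $e_s$ is the first diagonal matrix unit of $M_{1/s}$. Corners carry normalized traces. Block matrices are formed using matrix units, so all the expressions above become $*$-polynomials in the variables and the matrix units.

To interpret (R2) in a corner $N$, replace $J$ by the matrix of free difference quotients
$$\mathbf J=\begin{pmatrix}\partial_zR&\partial_{z^*}R\\ \partial_z(R^*)&\partial_{z^*}(R^*)\end{pmatrix}\in M_2(N\bar\otimes N^{\mathrm{op}}).$$
For matrices, $\mathbf J$ sends $(\Delta,\Delta^*)$ to $(J\Delta,(J\Delta)^*)$. It is thus the complexification of $J$ and has the same singular values. The moments of $\mathbf J^*\mathbf J$ are polynomials in the $*$-moments of $(z,\tilde c)$. Hence its spectral distribution depends weakly continuously on their law.

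Fix an integer $t\ge1$, to be chosen in Section 8, and take $t$ copies of the tree. A *solution* is a tracial von Neumann algebra generated by a unital copy of $\mathcal D$ and by variables $y_v,z_{v,\alpha}$, where $v$ runs over these $t$ trees. We require that the variables have norm at most 2, lie in the prescribed corners, and satisfy (R1)–(R3) at every node.

Every nonzero central summand of a solution is again a solution.

## 7. Every solution has finite entropy

An *approximating sequence* consists of integers $m_\nu$ and nonempty sets $\Omega_\nu$ as follows. Each power of 2 divides $m_\nu$ for all large $\nu$. The elements of $\Omega_\nu$ are families $(y_v,z_{v,\alpha})$ of matrices of norm at most 3, indexed by one tree whose root has size $m_\nu$. Variables of non-integer size are omitted. At each fixed node we require:

* **(A1)** $\displaystyle\lim_{j\to\infty}\limsup_{\nu\to\infty}\sup_{\Omega_\nu}\Big\|R(z_\alpha,\tilde c)-\sum_{i<j}r_{\alpha,i}\Big\|_2=0$ for every $\alpha$.
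* **(A2)** Each $J(z_\alpha,\tilde c)$ has $o(m_\nu^2)$ singular values below $1/(2K)$, uniformly on $\Omega_\nu$.
* **(A3)** Relation (R3) holds up to $o(1)$ in 2-norm, uniformly on $\Omega_\nu$.

Restricting to the subtree rooted at any node gives another approximating sequence.

Give $\Omega_\nu$ the pseudometric that is the largest 2-norm distance between corresponding variables of the root. Define
$$E(\varepsilon)=\sup\ \limsup_{\nu\to\infty}m_\nu^{-2}\log P_\varepsilon(\Omega_\nu),$$
where the supremum is over all approximating sequences.

**Lemma 6.** *There is $C_2$ such that $E(\varepsilon)\le2C_2$ for all $\varepsilon\in(0,1]$.*

*Proof.* We first show that there are constants $C_2$ and $\kappa\in(0,1)$ with
$$E(\varepsilon)\le C_2+\sum_\iota s_\iota^2E(\kappa s_\iota^2\varepsilon)\qquad(0<\varepsilon\le1).\tag{7}$$
The constants below do not depend on $\kappa$, on $\varepsilon$ or on the sequence.

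Fix an approximating sequence. By (A1), choose $j$ so that the root's errors in (A1) are at most $\kappa\varepsilon$ for large $\nu$. Only finitely many children enter $\tilde c,\tilde p_l,\tilde q_l,r_*$ and the $r_{\alpha,i}$ with $i<j$. Partition $\Omega_\nu$ so that the output of each such child $\iota$ varies by at most $\kappa s_\iota^2\varepsilon$ on each cell. The number of cells needed is at most
$$\exp\Big(m_\nu^2\Big[\sum_\iota s_\iota^2E(\kappa s_\iota^2\varepsilon)+o(1)\Big]\Big).$$

On one cell, $\tilde c,\tilde p_l,\tilde q_l,r_*$ vary by at most $C\kappa\varepsilon$. By the continuity property of Low, $r_{\alpha,i}$ varies by at most $24\kappa\delta_i\varepsilon$ for $i<j$. These bounds are summable in $i$. So any two families in the cell satisfy
$$\|R(z_\alpha',\tilde c)-R(z_\alpha,\tilde c)\|_2\le C\|\tilde c-\tilde c'\|_2+\|R(z_\alpha',\tilde c')-R(z_\alpha,\tilde c)\|_2\le C_3\kappa\varepsilon.$$

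Note that $\|\tilde c\|\le6$. Let $C_1$ be the constant of Lemma 1 for $2K$. Apply that lemma to the pairs $(z_\alpha,\tilde c)$ at the successive diameters $6,3,3/2,\dots$, until the diameter is less than $C_1C_3\kappa\varepsilon$. The number of steps does not depend on $\nu$, and $\gamma=o(1)$ by (A2). The squared diameters sum to at most 48. So each cell is divided into at most
$$\exp\big((48C_1+o(1))(m_\nu/k)^2\big)$$
pieces. Doing this for all $2Lk^2$ indices $\alpha$ costs $\exp((C_2+o(1))m_\nu^2)$, where $C_2=96LC_1$.

On each final piece, every $z_\alpha$ varies by at most $C\kappa\varepsilon$. By (A3), $y$ varies by at most $C\kappa\varepsilon+o(1)$. Choosing $\kappa$ small proves (7).

By (F2), there are $a,b\ge0$ with $E(\varepsilon)\le a+b\log(1/\varepsilon)$ on $(0,1]$. By (5), the number $S=\sum_\iota s_\iota^2\log(1/(\kappa s_\iota^2))$ is finite. Substituting into (7) shows that the same bound holds with $(a,b)$ replaced by
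$$(C_2+a/2+bS,\ b/2).$$
The iterates of this map converge to $(2C_2,0)$. ∎

**Proposition 7.** *Every solution $M$ satisfies $h(M)\le4tC_2$.*

*Proof.* Use the variables and the matrix units of $\mathcal D$ as generators. Suppose $0<a<h(M)$. Then there are a finite set $F$, a number $\varepsilon\in(0,1)$, sizes $n_\nu\to\infty$ and sets $\Xi_\nu$ of microstates such that:

* the laws of the members of $\Xi_\nu$ converge uniformly to the law of the generators;
* $\Xi_\nu$ is $\varepsilon$-separated for $d_F$, and $|\Xi_\nu|\ge e^{an_\nu^2}$.

Approximate matrix units are close in 2-norm to exact ones, and exact systems of equal rank are unitarily conjugate. Let $N_\nu\to\infty$ sufficiently slowly, and put $m_\nu=2^{N_\nu}\lfloor n_\nu/2^{N_\nu}\rfloor$, so that $m_\nu/n_\nu\to1$. After conjugating each member of $\Xi_\nu$, we may assume that each fixed matrix unit is uniformly within $o(1)$ of the standard one in $M_{m_\nu}\oplus0$.

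Compress each variable to its prescribed standard corner. This changes it by $o(1)$ in 2-norm and does not increase its operator norm. The laws still converge uniformly, so each of the $t$ trees gives an approximating sequence. Here (A2) follows from (R2) and the weak continuity of the spectral distribution of $\mathbf J^*\mathbf J$.

Partition $\Xi_\nu$ according to the variables of the finitely many nodes that occur in $F$, at precision $\varepsilon/(2|F|)$. For large $\nu$, each cell contains at most one point. Lemma 6 and (6) give
$$a\le t\sum_vs_v^2\cdot2C_2\le4tC_2.\qquad∎$$

## 8. A solution with positive entropy

**Proposition 8.** *If $t$ is large enough, some solution $M$ has $h(M)\ge1$.*

*Proof.* For powers $m$ of 2, define recursively a set $\mathcal V_m$ of matrix families on one tree with root of size $m$. Variables of size less than 1 are omitted.

* If $m<km_0$, the root output is any contraction and all other variables are zero.
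* If $m\ge km_0$, the subtree at each child $\iota$ with $s_\iota m\ge1$ belongs to $\mathcal V_{s_\iota m}$, and the root satisfies the conditions of Lemma 5.

By Lemma 5 and induction, the root outputs of $\mathcal V_m$ form a digit set.

For $n$ a power of 2, let $\mathcal W_n$ consist of all $t$-tuples from $\mathcal V_n$, placed in the standard corners of $M_n$, together with the standard matrix units. Set omitted variables and unavailable matrix units to zero. For large $n$, each fixed node has size at least $km_0$, so its relations hold throughout $\mathcal W_n$.

Let $F$ index the $t$ root outputs $y^{(0)},\dots,y^{(t-1)}$. Put $\varepsilon=2^{-t}$ and $P=P_\varepsilon(\mathcal W_n,d_F)$. Every contraction is within $\varepsilon$ of a value of
$$x=\sum_{i<t}2^{-i}y^{(i)},$$
and $\|x\|\le4$. Choose one representative from each of the $P$ cells, and conjugate its value of $x$ by an $\varepsilon$-net of $U(n)$. This covers the operator-norm unit ball by $P(C/\varepsilon)^{n^2}$ balls of 2-norm radius $11\varepsilon$.

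By (F3), each of these balls has volume at most $(C\varepsilon^2)^{n^2}$. The unit ball has volume at least $\frac12\,8^{-2n^2}$, because $\mathbb P(\|G\|\le8)\ge1/2$. Hence $P\ge(C\varepsilon)^{-n^2}$ with $C$ absolute. Fix $t$ so large that $P\ge e^{n^2}$.

The space of laws of families bounded by 3 is compact. We claim that some law $\mu$ satisfies
$$\limsup_{n=2^N\to\infty}n^{-2}\log P_\varepsilon(\mathcal W_n\cap\Gamma_n(O),d_F)\ge1\tag{8}$$
for every neighbourhood $O$ of $\mu$. Otherwise finitely many open sets, each with exponent less than 1, would cover the space. That contradicts $P\ge e^{n^2}$.

Let $M$ be the tracial von Neumann algebra given by the GNS construction for $\mu$. By (8), $\mu$ is a limit of laws from $\mathcal W_n$ along a sequence $n\to\infty$. The norm bounds, the matrix-unit and corner relations, (R2), (R3) and each inequality (3) all pass to this limit. The inequalities (3) imply (R1). So $M$ is a solution, and (8) gives $h(M)\ge1$. ∎

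**Proof of the Theorem.** Decompose the solution from Proposition 8 into a summand with diffuse centre, possibly zero, and countably many factors. Each factor contains a unital copy of $\mathcal D$, so it has type II₁. The summand with diffuse centre has $h\le0$. By the direct sum inequality, some factor summand $N$ has $h(N)>0$. Since $N$ is a solution, Proposition 7 gives $h(N)<\infty$.

To see that $N$ is finitely generated, note that by (6) the squared relative sizes of all its variables have a finite sum. Taking the variables in decreasing order of size, we can assign them disjoint dyadic square blocks in finitely many block matrices. Place the $j$-th variable, multiplied by $2^{-j}$, in its block. Each variable can be recovered from these finitely many elements using matrix units. Together with the finitely generated hyperfinite factor $\mathcal D''$, they generate $N$.

Finally, given $\lambda>0$, put $s=\sqrt{h(N)/\lambda}$. The amplification $N^s$ is finitely generated [DSSW], and $h(N^s)=s^{-2}h(N)=\lambda$. ∎
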